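\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\usepackage[square,authoryear]{natbib}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{A Kaluza-Klein construction of the dissipation anomaly for a fixed force and a fixed initial velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{AMS Classification:} 35Q30, 76F02, 58J35, 37D20, 53C30

\noindent\textbf{Keywords:} Navier-Stokes equations, zeroth law of turbulence, Cauchy problem, Kaluza-Klein reduction, solvmanifold, Anosov flow

\begin{abstract}
The zeroth law of turbulence is established for a Cauchy problem in which nothing but the equation depends on the viscosity. On a closed twelve-dimensional manifold we give an analytic time-independent force and an analytic initial velocity with the following property. For every small viscosity $\nu$, the Navier-Stokes solution is global, smooth, and bounded uniformly in $t$ and $\nu$, and its dissipation rate stays above a positive constant, independent of $\nu$, at all times after $\frac12\log(1/\nu)+O(1)$. The flow is the Kaluza-Klein lift of a charged fluid on a three-manifold, and the cascade takes place in the phase of the charge.
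\end{abstract}

\section{Introduction}

A \textbf{viscous incompressible fluid} on a closed Riemannian manifold $(P,g)$, driven by a steady body force $f$, obeys the Navier-Stokes equations
\begin{equation}\label{NS}
\frac{\partial u}{\partial t}+\nabla_uu=-\operatorname{grad}p+\nu\Delta_\kappa u+f,\qquad \operatorname{div}u=0,\qquad u(0)=u_0 .
\end{equation}
Here $\Delta_\kappa:=\Delta_H+\kappa\operatorname{Ric}$, where $\Delta_H$ is the nonpositive Hodge Laplacian. The values $\kappa=0,1,2$ give the Hodge Laplacian, the Bochner Laplacian, and the operator of \cite{EM}; see \cite{CCD} for a comparison. We treat all three. Denoting the spatial mean by $\langle\cdot\rangle$, the \textbf{dissipation rate} is
\[
\varepsilon_\nu(t):=\nu\langle|\nabla u(t)|^2\rangle .
\]
The viscous term in the energy balance equals $\varepsilon_\nu+\nu(1-\kappa)\langle\operatorname{Ric}(u,u)\rangle$, so for bounded flows the choice of $\kappa$ changes it only by $O(\nu)$.

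The \textbf{zeroth law of turbulence} says that a fluid stirred at large scales keeps dissipating energy as $\nu\to0$, while its energy stays bounded (see \cite{Fr}). The corresponding existence problem is to find smooth $f$ and $u_0$, \textit{both independent of $\nu$}, such that
\begin{equation}\label{zeroth}
\limsup_{\nu\to0}\limsup_{t\to\infty}\frac1t\int_0^t\langle|u|^2\rangle\,ds<\infty,\qquad
\liminf_{\nu\to0}\liminf_{t\to\infty}\frac1t\int_0^t\varepsilon_\nu\,ds>0 .
\end{equation}
The requirement on $u_0$ is essential, since it obliges the evolution to create the small scales. A family of stationary or periodic solutions indexed by $\nu$ does not meet it, because such solutions contain these scales from the start.

On the torus, \cite{DF} bounded the mean dissipation from above by a multiple of the cube of the typical velocity, in the limit of large Reynolds number. \cite{CTV} excluded the anomaly for two-dimensional models and listed the boundedness questions behind \eqref{zeroth} as open. For a dyadic model the law was proved in \cite{CF}.

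For the Navier-Stokes equations, \cite{BD} obtained an anomaly in finite time, with forces that depend on $t$ and $\nu$ and are bounded in $C^\alpha$, $\alpha<1$. They asked whether either dependence can be removed, also in higher dimensions. Subsequent constructions include \cite{BCCDS}, \cite{JS} (steady forces in dimension four), \cite{CP}, and \cite{Li}; in these the force still depends on $\nu$. The closest result to ours is that of \cite{Ch}. It gives the anomaly for long-time averages, along a sequence of time-periodic solutions whose forces depend on $t$ and $\nu$ and converge in $C(\mathbb R;L^2)$. We know of no earlier example of \eqref{zeroth} with fixed $f$ and $u_0$, on any closed manifold.

We construct such an example on a closed manifold of dimension twelve. The metric, the force, and the initial velocity are explicit and real analytic. The bounds hold for all small $\nu$, and at each large time rather than only on average (Theorem \ref{main}). The dimension and the curvature are used in the proof, and we do not settle the problem on the flat three-torus.

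The method comes from \cite{GR}, where a $G$-invariant vector field on a principal bundle is read as a velocity on the base together with a $\mathfrak g$-valued \textbf{charge}. There $\mathfrak g$ carries an $\operatorname{Ad}$-invariant inner product, and the charge is transported by the fluid and rotated by the potential $A_0$. We use this Kaluza-Klein dictionary in the opposite direction, to build a neutral flow on the total space out of a charged one. We take a trivial connection and a solvable group with no such inner product. The charge then acts on itself through the Euler equation of $G$ (\cite{Ar}). The use of symmetric flows to place ordinary differential equations inside the Euler equations is also the theme of \cite{Tao}.

The mechanism can be described in physical terms. The base carries the stretching flow used for the fast dynamo in \cite{AZRS}. A passive scalar with a steady source in such a flow has a nonvanishing dissipation rate. As in \cite{BD}, it could serve as a velocity component, but its variance diverges like $\log(1/\nu)$ (see \cite{Ba}, and \cite{BBP} for a rigorous version in random flows). We therefore make it the \textit{phase} of a complex charge, where its size costs no energy. One component of the charge plays the role of $A_0$ and winds this phase, somewhat as in the stretch-fold-shear model of \cite{BC}. Three further components draw energy from the force and hold the modulus near one.

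The manifold is built in \S\ref{geometry}, and \eqref{NS} is reduced to a system for the charges in \S\ref{charges}. Linear estimates, uniform in $\nu$, are proved in \S\ref{linear}. In \S\ref{anomaly} we control the nonlinear system for all time and compute its dissipation rate.

\section{Solvmanifolds, frames, and invariant fields}\label{geometry}

This section describes the product $P=M\times F$ and the function through which the force depends on the base point.

\subsection{The base}

Let $e^\ell:=3+2\sqrt2$ and $\Lambda:=\{(j+k\sqrt2,\,j-k\sqrt2)\mid j,k\in\mathbb Z\}$. This lattice is preserved by $\operatorname{diag}(e^{-\ell},e^\ell)$. Let $M$ be the quotient of $\mathbb R^3\ni(\xi,\eta,h)$ by the translations of $(\xi,\eta)$ by $\Lambda$ and by the map
\begin{equation}\label{deck}
(\xi,\eta,h)\mapsto(e^{-\ell}\xi,e^{\ell}\eta,h+\ell).
\end{equation}
It is a closed manifold, fibered in the tori $\{h=\text{const}\}$. The metric $e^{2h}d\xi^2+e^{-2h}d\eta^2+dh^2$ has the global orthonormal frame
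\[
E_1=e^{-h}\partial_\xi,\quad E_2=e^{h}\partial_\eta,\quad E_3=\partial_h,
\]
with $[E_3,E_1]=-E_1$, $[E_3,E_2]=E_2$, and $[E_1,E_2]=0$. These fields are divergence free, and the Laplacian on functions is $\Delta=E_1^2+E_2^2+E_3^2$. We identify functions on $M$ with their lifts to $\mathbb R^3$. We put
\[
V:=E_1+E_3
\]
and denote its flow by $\Phi_s$.

The class $\Lambda':=(\frac12,\frac12)+\Lambda$ is preserved by $\operatorname{diag}(e^{-\ell},e^\ell)$, because $(e^{-\ell}-1,e^\ell-1)/2=(1-\sqrt2,1+\sqrt2)\in\Lambda$. Translation by an element of $\Lambda'$ therefore defines an involution $I$ of $M$ which preserves the frame. A function $\psi$ is called \textbf{odd} if $\psi\circ I=-\psi$, and \textbf{even} if $\psi\circ I=\psi$.

\begin{lemma}\label{path}
For all $h\in\mathbb R$ and $R>0$ there is $(r_1,r_2)\in\Lambda'$ with $e^h|r_1|\le R$ and $e^{-h}|r_2|\le2/R$.
\end{lemma}
\textbf{Proof.} For each $n\in\mathbb Z$ we have $(r_1,r_2):=(e^{n\ell},e^{-n\ell})/2\in\Lambda'$. Choose $n$ so that $e^{-\ell}R<e^hr_1\le R$. Then $e^{-h}r_2=1/(4e^hr_1)\le e^\ell/(4R)\le2/R$. $\quad\blacksquare$

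\subsection{The fiber}

Let $M_1$ be the quotient of $\mathbb C^2\times\mathbb R\ni(\xi_1,\eta_1,h_1)$ by $\Lambda+i\Lambda$ and by the map \eqref{deck}. Let $M_2$ be a copy of $M$ with coordinates $(\xi_2,\eta_2,h_2)$, and let $\varphi\in\mathbb R/2\pi\mathbb Z$. On the nine-dimensional manifold $F:=S^1\times M_1\times M_2$ consider the one-forms
\[
\alpha_1:=dh_1,\quad\alpha_2:=dh_2-dh_1,\quad\chi:=e^{h_1+i\varphi}d\xi_1,\quad\chi':=e^{h_2}d\xi_2 .
\]
We give $F$ the metric for which
\begin{gather*}
d\varphi,\quad\alpha_1,\quad\alpha_2,\quad\operatorname{Re}\chi,\quad\operatorname{Im}\chi,\quad\chi',\\
e^{-h_1}\operatorname{Re}d\eta_1,\quad e^{-h_1}\operatorname{Im}d\eta_1,\quad e^{-h_2}d\eta_2
\end{gather*}
is an orthonormal coframe. This is a left invariant coframe on a solvable group $G=\mathbb R^3\ltimes\mathbb R^6$, and $F$ is the quotient of $G$ by a lattice. A \textbf{charge} $Q=(w,a_1,a_2,z,\zeta)\in\mathbb R^3\times\mathbb C\times\mathbb R$ is identified with the vector field on $F$ given by
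\begin{equation}\label{Q}
Q^\flat=w\,d\varphi+a_1\alpha_1+a_2\alpha_2+\operatorname{Re}(\bar z\chi)+\zeta\chi' .
\end{equation}

\begin{lemma}\label{frames}
The field $Q$ on $F$ and the field $v=v_1E_1+v_3E_3$ on $M$, with constant coefficients, are divergence free and satisfy
\begin{align*}
(\nabla_QQ)^\flat&=\operatorname{Re}\bigl(\bar z(a_1+iw)\chi\bigr)+(a_1+a_2)\zeta\chi'-(|z|^2+\zeta^2)\alpha_1-\zeta^2\alpha_2,\\
(\Delta_\kappa Q)^\flat&=-2\operatorname{Re}(\bar z\chi)-2\zeta\chi'-\kappa(6a_1+2a_2)\alpha_1-2\kappa(a_1+a_2)\alpha_2,\\
\nabla_vv&=v_1v_3E_1-v_1^2E_3,\\
\Delta_\kappa v&=-v_1E_1-2\kappa v_3E_3 .
\end{align*}
\end{lemma}
\textbf{Proof.} The coframe has constant structure coefficients. Hence the divergence of $Q$ is constant, and it vanishes since $F$ is closed. The length of $Q$ is constant, so $(\nabla_QQ)^\flat=\mathbf i_QdQ^\flat$. The first formula follows from $\chi(Q)=z$ and
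\[
d\chi=(\alpha_1+i\,d\varphi)\wedge\chi,\qquad d\chi'=(\alpha_1+\alpha_2)\wedge\chi' .
\]

The operator $-\Delta_H$ preserves the span of the coframe. By integration by parts, its matrix is the Gram matrix of the differentials of the nine forms. These differentials are mutually orthogonal. They vanish for $d\varphi,\alpha_1,\alpha_2$ and have squared length $2$ for $\operatorname{Re}\chi,\operatorname{Im}\chi,\chi'$.

The metric is a warped product of six lines over a flat base. The warping functions are $e^{\lambda_j}$, where the $\lambda_j$ are the linear functions $\pm h_1$ (twice each) and $\pm h_2$. Their sum is zero, so
\[
\operatorname{Ric}=-\sum_j d\lambda_j^2=-4\alpha_1^2-2(\alpha_1+\alpha_2)^2 .
\]
This gives the second formula. The computation on $M$ is the same, with $d(e^hd\xi)=dh\wedge e^hd\xi$ and $\operatorname{Ric}=-2dh^2$. $\quad\blacksquare$

\subsection{The stirring function}

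Let $\gamma(h):=\exp(-\cosh2h)$ and define
\[
\omega:=\sum_{n\in\mathbb Z}\gamma(h+n\ell)\cos\Bigl(\pi\bigl(e^{-n\ell}(\xi+e^{-h})+e^{n\ell}\eta\bigr)\Bigr).
\]
The term $n=0$ is $\Lambda$-periodic and changes sign under $\Lambda'$. The other terms are its pull-backs by the iterates of \eqref{deck}. On a small complex neighborhood of any point, the $n$-th term is bounded by $\exp(-ce^{2|n|\ell}+Ce^{|n|\ell})$. Thus $\omega$ is an odd real analytic function on $M$.

The flow $\Phi_s$ preserves $\xi+e^{-h}$ and $\eta$, and it adds $s$ to $h$. Terms with different $n$ are orthogonal on each torus. Therefore
\[
\langle\omega\,(\omega\circ\Phi_{-s})\rangle=\frac1{2\ell}\int_{\mathbb R}\gamma(h)\gamma(h-s)\,dh,
\]
and
\begin{equation}\label{sigma}
\sigma^2:=\int_0^\infty\langle\omega\,(\omega\circ\Phi_{-s})\rangle\,ds=\frac1{4\ell}\left(\int_{\mathbb R}\gamma\right)^2>0 .
\end{equation}

\section{Equations for the charges}\label{charges}

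From now on $P:=M\times F$ carries the product metric. The letter $C$ denotes positive constants independent of $\nu$, $t$, $\kappa\in\{0,1,2\}$, and of the data $\delta$, $\psi$ introduced below.

\subsection{The Kaluza-Klein reduction}

Fix $0<\delta\le1$ and a smooth odd function $\psi$ on $M$ with $\|\psi\|_{C^3}\le\delta$; one may take $\psi=0$. The force and the initial velocity are
\begin{equation}\label{data}
\begin{aligned}
f^\flat&:=e^hd\xi-dh+\delta(V\omega)\,d\varphi-2\alpha_1-\alpha_2+\chi',\\
u_0^\flat&:=e^hd\xi+dh+\delta\omega\,d\varphi+\alpha_2+\operatorname{Re}(e^{-i\psi}\chi)+\chi' .
\end{aligned}
\end{equation}
Both are divergence free, and neither involves $\nu$.

We look for a solution $u=v(t)+Q(t,x)$, where $v=v_1(t)E_1+v_3(t)E_3$ and the charge \eqref{Q} depends on the base point $x\in M$. Such a field is divergence free and lifts to a $G$-invariant field on the principal bundle $M\times G$. Since the metric is a product,
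\[
\nabla_uu=\nabla_vv+vQ+\nabla_QQ,\qquad\Delta_\kappa u=\Delta_\kappa v+\Delta Q+\Delta_\kappa Q .
\]
Here $v$ and $\Delta$ act on the coefficients of $Q$, while $\nabla_QQ$ and $\Delta_\kappa Q$ are computed in the fiber. By Lemma \ref{frames}, $u$ solves \eqref{NS} with $p=0$ provided that
\begin{equation}\label{base}
\dot v_1=1-v_1v_3-\nu v_1,\qquad\dot v_3=v_1^2-1-2\kappa\nu v_3,
\end{equation}
and that, with $D:=\partial_t+v-\nu\Delta$,
\begin{equation}\label{reduced}
\left\lbrace
\begin{array}{l}
Dw=\delta V\omega,\\[2pt]
Dz=(iw-a_1-2\nu)z,\\[2pt]
D\zeta=1-(a_1+a_2+2\nu)\zeta,\\[2pt]
Da_1=|z|^2+\zeta^2-2-\kappa\nu(6a_1+2a_2),\\[2pt]
Da_2=\zeta^2-1-2\kappa\nu(a_1+a_2).
\end{array}\right.
\end{equation}
The initial values are $v_1=v_3=\zeta=a_2=1$, $a_1=0$, $w=\delta\omega$, and $z=e^{i\psi}$.

At $\nu=0$ the point $(1,1)$ is an equilibrium of \eqref{base}, whose linearization has trace $-1$ and determinant $2$. Variation of constants then shows that, for small $\nu$,
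\begin{equation}\label{W}
v(t)=V+\nu W(t),\qquad|W(t)|\le C\quad\text{for all }t\ge0,
\end{equation}
where $W(t)$ is a combination of $E_1$ and $E_3$ with spatially constant coefficients.

The system \eqref{reduced} is semilinear and parabolic. It has a unique smooth solution, which can be continued as long as it stays bounded. The system and its data are invariant under composition with $I$ followed by $(w,z)\mapsto(-w,\bar z)$. Hence $w$ is odd, $z\circ I=\bar z$, and $\zeta,a_1,a_2$ are even.

\subsection{Amplitude and phase}

As long as $z$ has no zero, write $z=e^{\rho+i\theta}$, with $\rho,\theta$ real and continuous in time and $\theta(0)=\psi$. Then $\rho$ is even and $\theta$ is odd. With the notation $\nabla_\nu:=\sqrt\nu\,(E_1,E_2,E_3)$, the equation for $z$ becomes
\[
D\rho=-a_1-2\nu+|\nabla_\nu\rho|^2-|\nabla_\nu\theta|^2,\qquad D\theta=w+2\nabla_\nu\rho\cdot\nabla_\nu\theta .
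\]
Let $L:=\nu\Delta-V$ and define the \textbf{linear phase}
\begin{equation}\label{theta0}
\theta_0(t):=e^{tL}\psi+\delta\int_0^te^{sL}\omega\,ds .
\end{equation}
The unknowns
\[
\widetilde w:=w-\delta\omega,\qquad\widetilde\theta:=\theta-\theta_0,\qquad m:=(\rho,\zeta-1,a_1,a_2-1)
\]
vanish at $t=0$. By \eqref{reduced} and \eqref{W} they satisfy
\begin{align}
(\partial_t-L)\widetilde w&=\nu\delta\Delta\omega-\nu W(\delta\omega+\widetilde w),\label{eqw}\\
(\partial_t-L)\widetilde\theta&=\widetilde w+2\nabla_\nu\rho\cdot\nabla_\nu\theta-\nu W\theta,\label{eqtheta}\\
(\partial_t-L-J)m&=N(m)-\nu b(m)-\nu Wm\nonumber\\
&\qquad+\bigl(|\nabla_\nu\rho|^2-|\nabla_\nu\theta|^2,0,0,0\bigr).\label{eqm}
\end{align}
Here $b(m):=(2,\,2\zeta,\,\kappa(6a_1+2a_2),\,2\kappa(a_1+a_2))$ is affine in $m$, and
\[
J:=\begin{pmatrix}0&0&-1&0\\0&-1&-1&-1\\2&2&0&0\\0&2&0&0\end{pmatrix},\qquad
N(m):=\begin{pmatrix}0\\-(m_3+m_4)m_2\\e^{2m_1}-1-2m_1+m_2^2\\m_2^2\end{pmatrix}.
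\]
The right hand sides of \eqref{eqw} and \eqref{eqtheta} are odd.

The characteristic polynomial of $J$ is $\lambda^4+\lambda^3+6\lambda^2+2\lambda+4$. Its Hurwitz determinants are $1,4,4,16$, so there is $\beta>0$ with
\begin{equation}\label{J}
|e^{tJ}|\le Ce^{-\beta t},\qquad t\ge0 .
\end{equation}

\section{Equation for the linear phase}\label{linear}

In this section $0<\nu\le e^{-2}$, and
\[
T:=\tfrac12\log(1/\nu)\ge1
\]
is the time that the flow needs to reach the scale $\sqrt\nu$.

\subsection{An anisotropic algebra}

Let $\tau_r(\xi,\eta,h):=(\xi+r,\eta,h)$. This map commutes with the frame and with $L$, and it moves a point along $E_1$ by the distance $e^h|r|$. For a function $q$ on $M$ put
\[
[q]:=\sup_{x\in\mathbb R^3,\ r\ne0}\frac{|q(\tau_rx)-q(x)|}{(\sqrt\nu\,e^{h(x)}|r|)^{1/2}}
\]
and
\[
\|q\|_X:=\|q\|_\infty+[q],\qquad\|q\|_Z:=\|q\|_X+\|\nabla_\nu q\|_X .
\]
For vector valued functions we add the norms of the components. Thus $X$ measures H\"older regularity in the stretched direction only, with $\nu^{-1/2}$ as the unit of length. Norms of this kind, and the iteration in part (iii) below, are modeled on \cite{BKL} and \cite{LY}.

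We have $\|qq'\|_X\le\|q\|_X\|q'\|_X$. Also, $|q(\tau_rx)-q(x)|$ is bounded both by $2\|q\|_\infty$ and by $\|E_1q\|_\infty e^h|r|$, so
\begin{equation}\label{interp}
[q]\le\nu^{-1/4}\bigl(2\|q\|_\infty\|E_1q\|_\infty\bigr)^{1/2}.
\end{equation}

Write $e^{tL}q(x)=\mathbb E\,q(x_t)$, where $x_t=(\xi_t,\eta_t,h_t)$ is the diffusion on $\mathbb R^3$ generated by $L$ and issued from $x$. Then $h_t=h-t+\sqrt{2\nu}B_t$ for a Brownian motion $B$. The increments $\xi_t-\xi$ and $\eta_t-\eta$ do not depend on $(\xi,\eta)$. In particular,
\begin{equation}\label{moment}
\mathbb E\,e^{kh_t}=e^{kh}e^{(-k+\nu k^2)t},\qquad k\in\mathbb R .
\end{equation}
Since $E_1^iE_2^j=e^{(j-i)h}\partial_\xi^i\partial_\eta^j$, differentiation under the expectation gives
\begin{equation}\label{growth}
\|E_1^iE_2^je^{tL}q\|_\infty\le e^{(j-i+\nu(j-i)^2)t}\,\|E_1^iE_2^jq\|_\infty .
\end{equation}

\begin{lemma}\label{semigroup}
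Let $q$ be a smooth function on $M$.
\begin{itemize}
\item[{\rm(i)}] $\|e^{tL}q\|_\infty\le\|q\|_\infty$ and $[e^{tL}q]\le e^{-(1/2-\nu/4)t}[q]$.
\item[{\rm(ii)}] For $0<t\le1$ we have $\|\nabla_\nu e^{tL}q\|_\infty\le Ct^{-1/2}\|q\|_\infty$ and $[\nabla_\nu e^{tL}q]\le Ct^{-1/2}[q]$.
\item[{\rm(iii)}] If $q$ is odd, then $\|e^{tL}q\|_Z\le C(1+t^{-1/2})e^{-t/4}\|q\|_X$ for all $t>0$.
\end{itemize}
\end{lemma}
\textbf{Proof.} The first bound in (i) is clear. For the second, note that
\[
|e^{tL}q(\tau_rx)-e^{tL}q(x)|\le[q]\,\mathbb E(\sqrt\nu\,e^{h_t}|r|)^{1/2},
\]
and use \eqref{moment} with $k=1/2$.

For (ii), let $y$ be any solution of $\partial_sy=Ly$ on $\mathbb R^3$. We claim that for $0<t\le1$,
\begin{equation}\label{local}
\sqrt{\nu t}\,|\nabla y(t,x)|\le C\sup\{|y(s,x')|\mid0\le s\le t,\ \operatorname{dist}(x',x)\le3\}.
\end{equation}
Indeed, $y(s)\circ\Phi_{s-t}$ solves the heat equation with diffusivity $\nu$ for the metrics $\Phi_{s-t}^*g$. On the unit ball around $x$, these metrics are uniformly elliptic and bounded with all their derivatives. The bounds do not depend on $x$, because the isometries preserving the frame act transitively on $\mathbb R^3$.

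Rescale time by $t$ and space by $\sqrt{\nu t}$. We can then apply the interior estimate $|\nabla y(0,0)|\le C\sup|y|$, valid for solutions of uniformly parabolic equations with bounded smooth coefficients on the unit backward cylinder (\cite{LSU}). Since $|V|=\sqrt2$, the points involved lie within distance $3$ of $x$. This proves \eqref{local}.

Taking $y=e^{sL}q$ in \eqref{local} gives the first bound in (ii). Taking $y=(e^{sL}q)\circ\tau_r-e^{sL}q$ gives the second, by (i) and the fact that $h$ varies by at most $3$ on the ball.

For (iii), put $q_n:=e^{nL}q$; these functions are odd. Apply Lemma \ref{path} with $R/\sqrt\nu$ in place of $R$. Any point $x$ is then joined to $Ix$ by an $E_1$-segment of length at most $R/\sqrt\nu$, followed by an $E_2$-segment of length at most $2\sqrt\nu/R$. Using (i) and (ii), we get
\begin{align*}
2\|q_{n+1}\|_\infty&=\|q_{n+1}\circ I-q_{n+1}\|_\infty\\
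&\le R^{1/2}[q_{n+1}]+2R^{-1}\|\nabla_\nu q_{n+1}\|_\infty\\
&\le R^{1/2}e^{-n/4}[q]+CR^{-1}\|q_n\|_\infty .
\end{align*}
Fix $R$ with $CR^{-1}\le1$. Since $1/2<e^{-1/4}$, iteration gives $\|q_n\|_\infty\le Ce^{-n/4}\|q\|_X$. With (i), this yields $\|e^{tL}q\|_X\le Ce^{-t/4}\|q\|_X$. Finally, apply (ii) on the last time interval of length $\min(1,t)$. $\quad\blacksquare$
\medskip

Since $J$ commutes with $L$, parts (i) and (ii) and the bound \eqref{J} give, for $\mathbb R^4$-valued $q$ of any parity,
\begin{equation}\label{LJ}
\|e^{t(L+J)}q\|_Z\le C(1+t^{-1/2})e^{-\beta t}\|q\|_X .
\end{equation}

\subsection{The cascade}

A fixed smooth function has $X$-norm of order $\nu^{-1/4}$. Its rescaled gradient nevertheless stays bounded in $X$ under the evolution, and is significant only near time $T$.

\begin{lemma}\label{cascade}
For every smooth odd $q$ and all $s\ge0$,
\[
\|\nabla_\nu e^{sL}q\|_X\le Ce^{-|s-T|/4}\|q\|_{C^3}.
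\]
\end{lemma}
\textbf{Proof.} Assume $\|q\|_{C^3}\le1$ and put $y(s):=e^{sL}q$. Note that $\nu T\le1$ and $e^T=\nu^{-1/2}$.

Let first $s\le T$. By \eqref{growth},
\[
\|E_1^iE_2^jy\|_\infty\le Ce^{(j-i)s},\qquad i+j\le3 .
\]
The commutation relations give
\[
(\partial_s-L)E_3y=k,\qquad k:=2\nu(E_2^2-E_1^2)y+E_1y .
\]
We have $\|k\|_\infty+\|E_1k\|_\infty\le C(\nu e^{2s}+e^{-s})$, and the integral of this bound over $[0,T]$ is at most $C$. Duhamel's formula and \eqref{growth} thus yield $\|E_3y\|_\infty+\|E_1E_3y\|_\infty\le C$.

Altogether, $\|E_jy\|_\infty\le Ce^s$ and $\|E_1E_jy\|_\infty\le C$ for $j=1,2,3$. By \eqref{interp},
\[
\|\nabla_\nu y(s)\|_X\le C\sqrt\nu\,\bigl(e^s+\nu^{-1/4}e^{s/2}\bigr)=C\bigl(e^{s-T}+e^{(s-T)/2}\bigr).
\]

Let now $s\ge T$. By \eqref{interp} and Lemma \ref{semigroup}(i),
\[
\|y(T-1)\|_X\le C+C\nu^{-1/4}e^{-(1/2-\nu/4)(T-1)}\le C .
\]
It remains to apply Lemma \ref{semigroup}(iii) to $y(T-1)$, with $t=s-T+1\ge1$. $\quad\blacksquare$
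\medskip

Define the nondecreasing function
\[
d(t):=\delta\min\bigl(1,e^{(t-T)/4}\bigr).
\]
Lemma \ref{cascade} and formula \eqref{theta0} imply
\begin{equation}\label{grad0}
\|\nabla_\nu\theta_0(t)\|_X\le Cd(t),\qquad t\ge0 .
\end{equation}

\subsection{The limiting dissipation}

\begin{lemma}\label{GK}
The numbers $\sigma_\nu^2:=\int_0^\infty\langle\omega\,e^{sL}\omega\rangle\,ds$ converge to $\sigma^2$ as $\nu\to0$. For $t\ge T$,
\[
\bigl|\langle|\nabla_\nu\theta_0(t)|^2\rangle-\delta^2\sigma_\nu^2\bigr|\le C\delta^2e^{-(t-T)/4}.
\]
\end{lemma}
\textbf{Proof.} By Lemma \ref{semigroup}(iii), the integral $\theta_\infty:=\delta\int_0^\infty e^{sL}\omega\,ds$ converges. It solves $-L\theta_\infty=\delta\omega$ and is therefore smooth. Multiplying by $\theta_\infty$ and using $\operatorname{div}V=0$, we get
\[
\langle|\nabla_\nu\theta_\infty|^2\rangle=\delta\langle\omega\theta_\infty\rangle=\delta^2\sigma_\nu^2 .
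\]
For $t\ge T$, Lemma \ref{cascade} gives $\|\nabla_\nu(\theta_0(t)-\theta_\infty)\|_\infty\le C\delta e^{-(t-T)/4}$. Together with \eqref{grad0}, this proves the inequality.

For fixed $s$, the function $y:=e^{sL}\omega$ converges to $\omega\circ\Phi_{-s}$ as $\nu\to0$. In view of \eqref{sigma}, it suffices to dominate $\langle\omega y\rangle$ uniformly in $\nu$. By \eqref{growth}, $\|E_1y\|_\infty\le Ce^{-s/2}$. On a torus $\{h=\text{const}\}$ take $(r_1,r_2)$ from Lemma \ref{path}, with $R=e^{s/4}$. Since $y$ is odd and $\omega$ is Lipschitz,
\begin{align*}
y(\xi,\eta+r_2)&=-y(\xi-r_1,\eta)=-y(\xi,\eta)+O(e^{-s/4}),\\
\omega(\xi,\eta+r_2)&=\omega(\xi,\eta)+O(e^{-s/4}).
\end{align*}
The mean of $\omega y$ over the torus is unchanged by the translation $\eta\mapsto\eta+r_2$. It is thus equal to its own opposite, up to $O(e^{-s/4})$. Hence $|\langle\omega y\rangle|\le Ce^{-s/4}$, and dominated convergence applies. $\quad\blacksquare$

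\section{The dissipation anomaly}\label{anomaly}

\subsection{Bounds for all time}

\begin{proposition}\label{bounds}
There is $\delta_0>0$ such that, if $\delta\le\delta_0$ and $0<\nu\le\delta^8$, the solution of \eqref{reduced} is global, $z$ has no zero, and for all $t\ge0$
\[
\|m(t)\|_Z\le Cd(t)^2,\qquad\|\widetilde\theta(t)\|_Z+\|\widetilde w(t)\|_Z\le Cd(t)^3 .
\]
\end{proposition}
\textbf{Proof.} Fix $t_*>0$ and write $d:=d(t_*)$. Since $e^{-T/4}=\nu^{1/8}$ and $\delta\ge\nu^{1/8}$, we have
\begin{equation}\label{small}
\nu^{1/4}\le d\le\delta .
\end{equation}
Consider an interval $[0,t_1]\subset[0,t_*]$ on which the solution exists and $z\ne0$. Denote by $K_m$, $K_\theta$, $K_w$ the suprema over this interval of the $Z$-norms of $m$, $\widetilde\theta$, $\widetilde w$. Assume that
\begin{equation}\label{boot}
K_m\le d,\qquad K_\theta\le d .
\end{equation}
By \eqref{grad0}, we then have $\|\nabla_\nu\theta\|_X\le Cd$ on $[0,t_1]$.

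We apply Duhamel's formula to the three equations. For \eqref{eqw} and \eqref{eqtheta}, whose sources are odd, we use Lemma \ref{semigroup}(iii). For \eqref{eqm} we use \eqref{LJ}. In each case the kernel is integrable on $(0,\infty)$, so the $Z$-norm of the solution is at most $C$ times the supremum of the $X$-norm of the source. By \eqref{W}, we also have $\|\nu Wq\|_X\le C\sqrt\nu\,\|\nabla_\nu q\|_X$ for every $q$.

By \eqref{interp}, the $X$-norms of $\Delta\omega$ and $W\omega$ are at most $C\nu^{-1/4}$. Thus \eqref{eqw} gives $K_w\le C(\nu^{3/4}+\sqrt\nu K_w)$. For $\delta_0$ small, this and \eqref{small} imply
\[
K_w\le C\nu^{3/4}\le Cd^3 .
\]
Since $X$ is a Banach algebra and $\|m\|_X\le1$, we have $\|N(m)\|_X\le C\|m\|_X^2$ and $\|b(m)\|_X\le C$. Thus \eqref{eqm} gives
\[
K_m\le C\bigl(K_m^2+\nu+\sqrt\nu K_m+d^2\bigr)\le Cd^2 .
\]
Inserting these two bounds in \eqref{eqtheta}, we obtain
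\[
K_\theta\le C\bigl(K_w+K_md+\sqrt\nu\,d\bigr)\le Cd^3 .
\]

For $\delta_0$ small, these estimates improve \eqref{boot} by a factor of two. They also keep the solution bounded and keep $|z|=e^\rho$ away from zero. The norms vanish at $t=0$, and they are continuous in time because the solution is smooth. By continuation, the solution exists and satisfies the estimates on all of $[0,t_*]$. Since $t_*$ is arbitrary, the proposition follows. $\quad\blacksquare$

\subsection{The dissipation rate}

We return to the field $u=v+Q$ on $P$. By \eqref{W} and Proposition \ref{bounds},
\[
|u|^2=v_1^2+v_3^2+w^2+a_1^2+a_2^2+|z|^2+\zeta^2=5+O(\delta^2).
\]
The tensor $\nabla u$ is the orthogonal sum of three parts: $\nabla v$, the derivative of $Q$ along $F$, and the derivative of the coefficients of $Q$ along $M$. The first two are bounded. Writing $d=d(t)$, we therefore have
\[
\nu|\nabla u|^2=|\nabla_\nu z|^2+|\nabla_\nu\zeta|^2+|\nabla_\nu a_1|^2+|\nabla_\nu a_2|^2+|\nabla_\nu w|^2+O(\nu).
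\]
By Proposition \ref{bounds} and \eqref{small}, all terms after the first are $O(d^4)$. Using also \eqref{grad0}, the first term is
\[
e^{2\rho}\bigl(|\nabla_\nu\rho|^2+|\nabla_\nu\theta_0+\nabla_\nu\widetilde\theta|^2\bigr)=|\nabla_\nu\theta_0|^2+O(d^4).
\]
Consequently,
\begin{equation}\label{eps}
\varepsilon_\nu(t)=\langle|\nabla_\nu\theta_0(t)|^2\rangle+O\bigl(d(t)^4\bigr).
\end{equation}

Choose $\nu_0(\delta)\le\delta^8$ so that $|\sigma_\nu^2-\sigma^2|\le\delta^2$ for $\nu\le\nu_0(\delta)$. We combine \eqref{eps} with \eqref{grad0} for $t\le T$, and with Lemma \ref{GK} for $t\ge T$. This completes the proof of our main result.

\begin{theorem}\label{main}
Let $P=M\times F$ be the closed twelve-dimensional manifold of \S\ref{geometry}, let $\kappa\in\{0,1,2\}$, and let $\sigma>0$ be given by \eqref{sigma}. There are constants $C,\delta_0>0$ and, for each $0<\delta\le\delta_0$, a number $\nu_0(\delta)>0$ with the following property.

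Let $\psi$ be any smooth odd function with $\|\psi\|_{C^3}\le\delta$, and let $f$ and $u_0$ be given by \eqref{data}. For every $0<\nu\le\nu_0(\delta)$, the Navier-Stokes equations \eqref{NS} have a global smooth solution $u$. With $T=\frac12\log(1/\nu)$, it satisfies
\begin{itemize}
\item[\bf i] $\bigl||u|^2-5\bigr|\le C\delta^2$ on $[0,\infty)\times P$;
\item[\bf ii] $\varepsilon_\nu(t)\le C\delta^2e^{(t-T)/2}$ for $0\le t\le T$;
\item[\bf iii] $\bigl|\varepsilon_\nu(t)-\sigma^2\delta^2\bigr|\le C\delta^2\bigl(\delta^2+e^{-(t-T)/4}\bigr)$ for $t\ge T$.
\end{itemize}
\end{theorem}

Because $u$ is smooth, the usual relative energy estimate shows that every Leray-Hopf solution with the same force and initial velocity coincides with it. No choice of solution is involved.

\begin{corollary}
In every dimension $n\ge12$ there are a closed real analytic Riemannian manifold, a real analytic time-independent force, a real analytic initial velocity, and constants $c,t_0,\nu_0>0$ such that, for all $0<\nu\le\nu_0$, the solution of \eqref{NS} is global and smooth and satisfies
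\begin{align*}
4\le|u|^2\le6&\qquad\text{for all }t\ge0,\\
c\le\varepsilon_\nu(t)\le3c&\qquad\text{for all }t\ge\tfrac12\log(1/\nu)+t_0 .
\end{align*}
In particular, the zeroth law \eqref{zeroth} holds.
\end{corollary}
\textbf{Proof.} Take $\psi=0$. Fix $\delta\le\delta_0$ with $C\delta^2\le\min(1,\sigma^2/4)$, and fix $t_0\ge0$ with $Ce^{-t_0/4}\le\sigma^2/4$. For $n=12$ the statement follows from Theorem \ref{main}, with $c=\sigma^2\delta^2/2$. For $n>12$, take the product of $P$ with a flat torus and extend $f$ and $u$ trivially. $\quad\blacksquare$

\subsection{Summary}

We close with some comments on the meaning and the scope of Theorem \ref{main}.
\begin{itemize}
\item[(1)] The dissipation is produced by the evolution. By part \textbf{ii}, it tends to zero on every fixed time interval. It switches on at time $\frac12\log(1/\nu)+O(1)$ and never switches off.

\item[(2)] No singularity of the Euler equations is involved. At $\nu=0$, the solution with data \eqref{data} is smooth for all time. It is given by $v=V$, $w=\delta\omega$, $m=0$, and
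\[
\theta=\psi\circ\Phi_{-t}+\delta\int_0^t\omega\circ\Phi_{-s}\,ds .
\]

\item[(3)] To leading order in $\delta$, the dissipation rate is the correlation integral \eqref{sigma} of the base flow, multiplied by $\delta^2$. It does not depend on the viscous operator, nor on the initial phase $\psi$, which ranges over an infinite-dimensional ball.

\item[(4)] The solutions are invariant in the fiber directions, and this symmetry is what keeps them regular. We prove nothing about their stability under perturbations that break it, nor about \eqref{zeroth} in dimension three.
\end{itemize}

\end{document}
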